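\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\bA}{\mathbf A}
\newcommand{\sG}{\mathsf G}
\newcommand{\sH}{\mathsf H}
\newcommand{\CH}{\mathcal H}
\newcommand{\CO}{\mathcal O}
\newcommand{\oH}{\operatorname{H}}
\newcommand{\oB}{\mathrm B}
\newcommand{\oR}{\mathrm R}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\ct}{\mathrm{ct}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{remarks}[thm]{Remarks}
\newtheorem{examples}[thm]{Examples}

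\begin{document}

\title[Low degree integral cohomologies]{Low degree integral cohomologies of orthogonal and unitary congruence groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in degrees below the rank, the cohomology of the adelic quotient of a spin or special unitary group in sufficiently many variables does not depend on the underlying form. The coefficients are arbitrary, and the form may be anisotropic. This gives a congruence subgroup theorem in higher degrees, and expresses low degree torsion cohomologies of cocompact congruence groups through local data and Hermitian $K$-theory.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Stability of low degree cohomologies of adelic quotients}
Let $k$ be a number field, and let $k'$ be either $k$ or a quadratic field extension of $k$. By a \emph{space} we mean a $k'$-vector space $V$, of finite dimension at least $5$, with a non-degenerate Hermitian form $\la\,,\ra$ (a symmetric bilinear form if $k'=k$). Put
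\[
 \sG_V:=\Spin(V)\ \text{ if }k'=k,\qquad \sG_V:=\mathrm{SU}(V)\ \text{ otherwise}.
\]
This is a simply connected, absolutely almost simple algebraic group over $k$. Put $k_\infty:=k\otimes_\Q\R$, and write $G_V$ for the connected Lie group $\sG_V(k_\infty)$. Fix a finite set $S$ of places of $k$ which contains the archimedean ones, and let $\A_S$ be the ring of adeles outside $S$.

Fix an arbitrary abelian group $\Lambda$. Define
\[
 \CH^i(V):=\varinjlim_K\ \oH^i_{\sG_V(k)}\bigl(G_V\times \sG_V(\A_S)/K;\,\Lambda\bigr),
\]
where $K$ runs over the open compact subgroups of $\sG_V(\A_S)$, and the subscript indicates equivariant cohomology. If $S$ contains no finite place, this is the \v Cech cohomology of the adelic quotient $\sG_V(k)\backslash\sG_V(\A_k)$. The group $\sG_V(\A_S)$ acts smoothly on $\CH^i(V)$, and an inclusion $V\subset V'$ of spaces gives a restriction map $\CH^i(V')\to\CH^i(V)$.

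\begin{dfn}\label{sv}
Let $r_w(V)$ be the $k_w$-rank of $\sG_V$, and let $n=\dim V$. Set
\[
 s_V:=\max\Bigl\{\min\Bigl(\sum_{w\in S}r_w(V),\ \Bigl\lfloor\frac n3\Bigr\rfloor-1\Bigr),\ 
 \min\Bigl(\max_{w\in S}r_w(V),\ \Bigl\lfloor\frac n2\Bigr\rfloor-2\Bigr)\Bigr\}.
\]
\end{dfn}

\begin{examples}\label{exs}
Suppose that $k$ is totally real, and that $k'$ is $k$ or a CM field.

(a) Let $V$ have signature $(p,q)$ at one real place, with $p\geq q+4$, and be definite at the others. If $S$ contains no finite place, then $s_V=q$.

(b) Let $V$ have signature $(n-1,1)$ at $t$ real places, with $n\geq 3t+3$, and be definite at the others. If $S$ contains no finite place, then $s_V=t$.

(c) If $S$ contains a finite place, then $s_V=\lfloor n/2\rfloor-2$, even when $V$ is totally definite.
\end{examples}

Our main result is as follows.

\begin{thm}\label{main}
Let $V\subset V'$ be spaces, and let $i<s_V$. Then the restriction map $\CH^i(V')\to\CH^i(V)$ is an isomorphism, and $\sG_V(\A_S)$ acts trivially on $\CH^i(V)$.
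\end{thm}

No condition is imposed on the signatures of $V'$. Thus an anisotropic form may be replaced by a hyperbolic one, and the common value of $\CH^i(V)$ may then be read off from $K$-theory. We spell this out for $k'=k$. Let $\CO$ be the ring of $S$-integers, and let $\sH$ be the split group scheme $\Spin_{2l}$, with $l\geq\dim V$. The group $\sH(\CO)$ is perfect (see \cite{Ma}). For a nonzero ideal $I\subset\CO$, let $\Phi_I$ be the homotopy fibre of
\begin{equation}\label{phi}
 \oB\sH(\CO)^+\longrightarrow \oB\sH(\CO/I)^+\times\oB\sH(k_\infty).
\end{equation}
Here ``$+$'' is Quillen's plus construction, and $\sH(k_\infty)$ has its Lie group topology. In the limit $l\to\infty$, the homotopy groups in degrees $\geq3$ of the two plus constructions are Karoubi's orthogonal $K$-groups of $\CO$ and $\CO/I$.

\begin{thm}\label{ktheory}
Suppose that $k'=k$. Then
\[
 \CH^i(V)\cong\varinjlim_I\oH^i(\Phi_I;\Lambda)\qquad\text{for all }i<s_V.
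\]
\end{thm}

\begin{remark}
The closest earlier results concern $\mathrm{SL}_n$. Calegari and Emerton \cite{CE} proved that its completed homology stabilizes, and has trivial action, when $n$ is large compared with the degree. Calegari \cite{Ca} identified the limit by $K$-theory, and our passage from Theorem \ref{main} to Theorem \ref{ktheory} follows his argument. See also \cite{Ch,Pu,RW}. For the full isometry groups of sums of squares over rings of $S$-integers, homological stability is due to Collinet \cite{Co}. Theorem \ref{main} applies to all levels of an anisotropic group, and it compares forms of different signatures.
\end{remark}

\subsection{Low degree cohomologies of congruence groups}
A congruence group is a group $\Gamma=\sG_V(k)\cap K$, with $K$ as above. It is a lattice in $\prod_{w\in S}\sG_V(k_w)$, and is cocompact when $V$ is anisotropic.

\begin{thm}\label{cong}
Suppose that $s_V\geq1$.

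\textup{(a)} For $i<s_V$, the group $\sG_V(\A_S)$ acts trivially on $\varinjlim_\Gamma\oH^i(\Gamma;\Lambda)$, where $\Gamma$ runs over the congruence groups.

\textup{(b)} Let $\ell$ be a prime and $\Lambda=\F_\ell$. Let $\Gamma=\sG_V(k)\cap K$, and let $M$ be a smooth representation of $K$ on a finite dimensional $\F_\ell$-vector space. There is a first quadrant spectral sequence converging to $\oH^{m+b}(\Gamma;M)$ such that
\[
 E_2^{m,b}=\bigoplus_{m'+m''=m}\oH^{m'}_{\ct}(K;M)\otimes\oH^{m''}(\oB G_V;\F_\ell)\otimes\CH^b(V)\qquad\text{for all }b<s_V.
\]
\end{thm}

The first two factors are local, and the third depends only on $k'/k$, $S$ and $\ell$.

\begin{cor}\label{corcong}
Keep the notation of Theorem \ref{cong}, and let $i<s_V$.

\textup{(a)} If $\oH^m_{\ct}(K;M)=0$ for all $m\leq i$, then $\oH^i(\Gamma;M)=0$.

\textup{(b)} If $K'\subset K$ is an open subgroup such that $\oH^*_{\ct}(K;\F_\ell)\to\oH^*_{\ct}(K';\F_\ell)$ is bijective, then $\oH^i(\Gamma;\F_\ell)\to\oH^i(\Gamma\cap K';\F_\ell)$ is bijective.

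\textup{(c)} If no place of $S$ lies above $\ell$, then at every tame level the $i$-th completed cohomology with coefficients in $\F_\ell$ is finite, and $\sG_V(k\otimes\Q_\ell)$ acts trivially on it.
\end{cor}

\begin{remarks}
(a) With complex coefficients, Li and Sun \cite{LS} improved Borel's theorem \cite{Bo} by showing that a congruence subgroup of a reductive group $G$ has only invariant cohomology below the Vogan--Zuckerman bound $r_G$. For cocompact lattices in real and $p$-adic groups, see \cite{BW,Ga}. These proofs use harmonic analysis and do not see torsion. In Examples \ref{exs}(a), with $q\geq1$, one has $s_V=r_{G_V}$, so Theorem \ref{cong} is an integral counterpart of the theorem of Li and Sun in the whole of its range. In Examples \ref{exs}(b) one has $r_{G_V}=1$ and $s_V=t$. For totally definite quadratic forms and one finite place in $S$, Theorem \ref{cong} covers the range of Garland's theorem, except for at most two degrees.

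(b) For $i=0$, Theorem \ref{cong}(a) is strong approximation. For $i=1$ and $\Lambda=\Q/\Z$, it says that $\sG_V(\A_S)$ acts trivially on the abelianized congruence kernel. Kneser \cite{Kn} proved that the whole congruence kernel is central for spin groups with $n\geq8$ and $\sum_{w\in S}r_w(V)\geq2$. The central congruence kernel is computed in \cite{PrR}.

(c) Other work on torsion concerns growth rates, as in \cite{ABFG,Sl}, or generic Hecke eigensystems on Shimura varieties, as in \cite{CS}. We know of no earlier description of $\CH^i(V)$ with torsion coefficients for anisotropic $V$ and $i\geq2$.

(d) The range in Examples \ref{exs}(a) is optimal, since for anisotropic $V$ there are non-invariant complex classes in degree $q$ (see \cite{MR}, \cite[Chapter VIII]{BW} and \cite{Li}). On the other hand, the terms involving $n$ in Definition \ref{sv} come from the method, and we do not treat groups of other types. It is natural to ask whether Theorem \ref{cong}(a) holds below the $S$-rank for all simply connected simple groups. In degree one this is the abelian part of Serre's conjecture.
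\end{remarks}

The following example shows that the above results lead to complete computations. The groups in it act freely and cocompactly on a building of dimension at most $n/2$.

\begin{thm}\label{example}
Let $\mathrm O_n$ be the orthogonal group of $x_1^2+\dots+x_n^2$. For $t\geq1$, let $\Gamma(3^t)$ be the kernel of $\mathrm O_n(\Z[\frac12])\to\mathrm O_n(\Z/3^t)$. Then
\[
 \oH^i(\Gamma(3^t);\F_2)=0\qquad\text{for }1\leq i\leq \tfrac n2-3.
\]
\end{thm}

To our knowledge, the idea of comparing the mod $2$ cohomologies of $\mathrm O_n(\Z[\frac12])$ and $\mathrm O_n(\F_3)$ is due to Henn and Lannes.

To prove Theorem \ref{main}, we resolve the adelic quotient by tuples of rational vectors which are all close, at the places outside $S$, to one vector $a$. We compare this resolution with a complex of adelic tuples whose Gram matrices are rational. Since the neighborhood of $a$ is arbitrary, we get information about the single stabilizer of $a$, rather than about all its conjugates together. The local ranks add up because the Gram matrices may be taken to be positive definite at all the relevant real places but one. This is carried out in Sections \ref{seccomplex} and \ref{secproof}. The other results are deduced in Section \ref{seclow}.

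\section{Preliminaries on adelic quotients and their cohomologies}

Put $\bA:=k_\infty\times\A_S$. By the places of $\bA$ we mean the archimedean places and the places outside $S$. Cohomology of topological spaces is sheaf cohomology, with coefficients in $\Lambda$ unless another choice is indicated.

\subsection{Borel constructions}
Write $[V]$ for the Borel construction of the left action of the discrete group $\sG_V(k)$ on $\sG_V(\bA)$. It is functorial for isometric embeddings, and $\sG_V(\bA)$ acts on it by right translations. The subgroup $G_V$ is connected, so it acts trivially on cohomology. Conjugation by $\gamma\in\sG_V(k)$ is homotopic to right translation by $\gamma^{-1}$.

\begin{lem}\label{compact}
One has $\oH^i([V])=\CH^i(V)$. If $\pi$ is a locally trivial bundle with fibre homotopy equivalent to $[V]$, then the stalks of $\oR^i\pi_*\Lambda$ are the $i$-th cohomologies of the fibres.
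\end{lem}
\begin{proof}
For small $K$, the quotient $[V]/K$ is a finite disjoint union of $G_V$-bundles over classifying spaces of torsion-free $S$-arithmetic groups. By \cite{BS}, it is homotopy equivalent to a finite complex. Pulling back the principal $K$-bundle $[V]\to[V]/K$ to this complex, we obtain a compact Hausdorff space which is $K$-equivariantly homotopy equivalent to $[V]$. The first assertion now follows from the continuity of \v Cech cohomology. The second follows from homotopy invariance and proper base change.
\end{proof}

\subsection{Descent}
A semi-simplicial set is \emph{$d$-acyclic} if its reduced integral homology vanishes in degrees $\leq d$. In particular, $(-1)$-acyclic means nonempty.

\begin{lem}\label{descent}
Let $Z_\bullet\to B$ be an augmented semi-simplicial topological space. Suppose that for every germ of a continuous map from a pointed topological space to $B$, the semi-simplicial set of germs of its lifts to $Z_\bullet$ is $d$-acyclic. Then for every complex $C$ of abelian groups in non-negative degrees, the map $\oH^i(B;C)\to\oH^i(Z_\bullet;C)$ is bijective for $i\leq d$.
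\end{lem}
\begin{proof}
Consider sheaves, for open coverings, on a small full subcategory of topological spaces which contains $B$ and the $Z_m$ and is closed under passing to open subsets. Write $\Z[Z]$ for the free abelian sheaf on $Z$, so that $\mathrm{Ext}^i(\Z[Z],C)=\oH^i(Z;C)$. Exactness may be checked on germs. Hence the cone of $\Z[Z_\bullet]\to\Z[B]$ has no homology in degrees $\leq d+1$. Now apply $\oR\mathrm{Hom}(\,\cdot\,,C)$.
\end{proof}

If the maps $Z_m\to B$ are local homeomorphisms, the hypothesis just says that the fibres are $d$-acyclic.

\subsection{Orbits and normal subgroups}
We use the following standard facts about $\sG=\sG_V$ (see \cite[Chapters 6 and 7]{PR}).
\begin{itemize}
\item $\oH^1(k_v,\sG)$ is trivial for finite $v$, and $\oH^1(k,\sG)\to\prod_{w\mid\infty}\oH^1(k_w,\sG)$ is bijective.
\item If $r_w(V)\geq1$, then $\sG(k)$ is dense in the group of adelic points outside $w$.
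\item For finite $v$, the group $\sG(k_v)$ is perfect and its proper normal subgroups are central.
\end{itemize}
The last fact has two consequences. First, a smooth action of $\sG(\A_S)$ or $\sG(k_v)$ is trivial if it is trivial on the graded pieces of a finite filtration. Second, a closed normal subgroup of $\sG(\A_S)$ which contains a non-central element of $\sG(k)$ is the whole group.

\begin{lem}\label{orbits}
Let $J$ be an invertible Hermitian matrix over $k'$ of size at most $\dim V-5$. Let $\mathsf X$ be the $k$-variety of tuples in $V$ with Gram matrix $J$. Then every $\sG_V(\bA)$-orbit in $\mathsf X(\bA)$ contains exactly one $\sG_V(k)$-orbit of rational tuples. The orbit maps are open and have continuous local sections. For almost all $v$, the integral points of $\sG_V$ at $v$ act transitively on those of $\mathsf X$.
\end{lem}
\begin{proof}
We may suppose that $\mathsf X(\bA)\neq\emptyset$. At the finite places in $S$, the matrix $J$ is represented by $V$ because the codimension is at least $3$. The Hasse principle for forms gives a tuple $\sigma\in\mathsf X(k)$, and then $\mathsf X=\sG_V/\sG_{\sigma^\perp}$. Over every field containing $k$, the orbits correspond to the kernel of the map from $\oH^1$ of $\sG_{\sigma^\perp}$ to $\oH^1$ of $\sG_V$. So there is one orbit at each finite place, and the rational orbits correspond bijectively to the orbits over $k_\infty$. The rest follows from Lang's theorem, Hensel's lemma and the implicit function theorem.
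\end{proof}

A \emph{signature place} is a real place $w$ of $k$ such that $k'\otimes_kk_w$ is a field. If $V$ has signature $(p,q)$ there, then $r_w(V)=\min(p,q)$. At every other place,
\begin{equation}\label{witt}
 r_w(V)\geq r\qquad\text{whenever }\dim V\geq2r+3.
\end{equation}

\section{Low degree cohomologies}\label{seclow}

In this section we assume Theorem \ref{main}.

\subsection{Proofs of Theorem \ref{cong} and Corollary \ref{corcong}}
By strong approximation, $[V]/K$ is the Borel construction of $\Gamma=\sG_V(k)\cap K$ acting on $G_V$. This is the homotopy fibre of $\oB\Gamma\to\oB G_V$. The limit of the Serre spectral sequences is a $\sG_V(\A_S)$-equivariant spectral sequence
\[
 \oH^m(\oB G_V;\CH^b(V))\Rightarrow\varinjlim_\Gamma\oH^{m+b}(\Gamma;\Lambda).
\]
The action on the left hand side is trivial for $b<s_V$. This proves Theorem \ref{cong}(a).

Let $K'$ be an open normal subgroup of $K$ which acts trivially on $M$. The homotopy fibre of $\oB\Gamma\to\oB(K/K')\times\oB G_V$ is $[V]/K'$. Take the Serre spectral sequence with coefficients in $M$, and pass to the limit over $K'$. Since $K$ acts trivially on $\CH^b(V)$ for $b<s_V$, we get Theorem \ref{cong}(b).

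Part (a) of the corollary is immediate. Part (b) follows from it and Shapiro's lemma, on taking for $M$ the $\F_\ell$-valued functions on $K/K'$ modulo the constants.

For part (c), let $K^\ell$ be the tame level, and let
\[
 \widetilde\oH^i:=\varinjlim_{K_\ell}\oH^i(\sG_V(k)\cap K^\ell K_\ell;\F_\ell).
\]
The spectral sequence $\oH^m_{\ct}(K^\ell;\varinjlim_\Gamma\oH^b(\Gamma;\F_\ell))\Rightarrow\widetilde\oH^{m+b}$ shows that $\sG_V(k\otimes\Q_\ell)$ acts trivially on $\widetilde\oH^i$ for $i<s_V$. Hence $\widetilde\oH^i$ is the term $E_2^{0,i}$ of the spectral sequence
\[
 \oH^m_{\ct}(K_\ell;\widetilde\oH^b)\Rightarrow\oH^{m+b}(\sG_V(k)\cap K^\ell K_\ell;\F_\ell).
\]
The abutment is finite in each degree by \cite{BS}, and so is $\oH^*_{\ct}(K_\ell;\F_\ell)$ by \cite{La}. The finiteness of $\widetilde\oH^i$ follows by induction on $i$.

\subsection{Proof of Theorem \ref{ktheory}}\label{seck}
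The hyperbolic space $V'$ of dimension $2l$ contains $V$. By Theorem \ref{main}, it suffices to compute $\CH^i(V')$ for $i<s_{V'}$. Put
\[
 B_I:=\oB\sH(\CO/I)\times\oB\sH(k_\infty),
\]
and let $Z_I$ be the homotopy fibre of $\oB\sH(\CO)\to B_I$. As above, $\varinjlim_I\oH^b(Z_I)=\CH^b(V')$.

We use a functorial plus construction. Let $P_I\to B_I$ be the homotopy pullback of \eqref{phi}. Acyclic maps are stable under homotopy pullback, so $\oB\sH(\CO)\to P_I$ is an isomorphism on cohomology. On the fibres over $B_I$, it induces a map $Z_I\to\Phi_I$. Therefore the relative Serre spectral sequence, with
\[
 E_2^{m,b}=\varinjlim_I\oH^m(B_I;\oH^b(\Phi_I,Z_I)),
\]
converges to zero.

Put $D^b:=\varinjlim_I\oH^b(\Phi_I,Z_I)$, and suppose that $b$ is minimal with $D^b\neq0$. Then $E_2^{0,b}=0$, so $D^b$ has no nonzero $\sH(\CO)$-invariant element. But there is an exact sequence
\[
 \CH^{b-1}(V')\to D^b\to\varinjlim_I\oH^b(\Phi_I).
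\]
The action on the last term is trivial, since the target of \eqref{phi} is simply connected. If $b\leq s_{V'}$, the action on the first term is trivial too, which is a contradiction. Hence $D^b=0$ for $b\leq s_{V'}$, and the theorem follows.

\subsection{Proof of Theorem \ref{example}}
Take $k=k'=\Q$, $S=\{\infty,2\}$ and $\Lambda=\F_2$. Let $V$ be the sum of $n$ squares, so that $s_V=\lfloor n/2\rfloor-2$. The inclusion of $V$ in the hyperbolic space $V'$ of dimension $2l\geq2n$ may be defined over $\CO=\Z[\frac12]$. An element of $\Gamma(3)$ has determinant $1$. Its spinor norm is $1$ or $2$ and is a square modulo $3$, so it is $1$. Thus $\Gamma(3^t)$ is identified with the principal congruence subgroup of level $3^t$ in $\sG_V(\CO)$. By Corollary \ref{corcong}(b), we may assume that $t=1$. We need two known results.

The first is Friedlander's theorem \cite[Theorem 12.2]{Fr}: for a connected reductive group $\sG$ over $\F_p$, with $p$ odd, the $2$-completion of $\oB\sG(\F_p)$ is the space of homotopy fixed points of Frobenius on the $2$-completed \'etale classifying space of $\sG_{\overline\F_p}$. Since $\oB\Spin_n(\C)\to\oB\Spin_{2l}(\C)$ is $n$-connected, it follows that $\sG_V(\F_p)\to\sG_{V'}(\F_p)$ is an isomorphism on mod $2$ cohomology in degrees $\leq n-3$.

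The second is the theorem of Berrick and Karoubi \cite{BK}: for the infinite split orthogonal group $\mathrm O$, the square
\[
 \begin{array}{ccc}
 \oB\mathrm O(\Z[\frac12])^+&\longrightarrow&\oB\mathrm O(\R)\\
 \downarrow&&\downarrow\\
 \oB\mathrm O(\F_3)^+&\longrightarrow&\oB\mathrm O(\C)
 \end{array}
\]
is homotopy cartesian after $2$-completion. Here $\R$ and $\C$ have their usual topologies, and the lower map is the Brauer lift. The right vertical map is surjective on $\pi_2$, so the square of universal covers is also homotopy cartesian. On taking the fibres of the compatible maps to $K(\Z/2,2)$ which classify the spin extensions, we get the same statement for $\Spin$. Hence, for $l=\infty$, the space $\Phi_{(3)}$ is $2$-adically equivalent to $\sH(\C)$. Under this equivalence, the natural map $\sH(\R)\to\Phi_{(3)}$ becomes the inclusion, up to inversion.

Let $K_V$ be the subgroup of level $3$ in $\prod_{p\neq2}\sG_V(\Z_p)$, and put $Z_V:=[V]/K_V$. Define $Z_{V'}$ likewise. Compare the spectral sequence
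\[
 \oH^m_{\ct}(K_V;\CH^b(V))\Rightarrow\oH^{m+b}(Z_V)
\]
with the one for $V'$. By Theorem \ref{main} and Friedlander's theorem, $Z_V\to Z_{V'}$ is an isomorphism on cohomology in degrees $<s_V$. The spectral sequence for $V'$ also shows that $\sH(\F_3)$ acts unipotently, hence trivially, on $\oH^b(Z_{V'})$ for $b<s_{V'}$. So the argument of Section \ref{seck} applies to the single ideal $I=(3)$. We conclude that $Z_V\to\Phi_{(3)}$ is an isomorphism on mod $2$ homology in degrees $<s_V$, for every $l\geq n$, and therefore for $l=\infty$.

The map from the compact group $G_V$ to $\sH(\C)$ is $(n-1)$-connected. It follows that in the fibration $G_V\to Z_V\to\oB\Gamma(3)$, restriction to the fibre is bijective in degrees $<s_V$. Surjectivity shows that no differential of the Serre spectral sequence reaches $E^{i,0}$ for $i<s_V$. Injectivity then gives $\oH^i(\Gamma(3);\F_2)=0$ for $1\leq i<s_V$.

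\section{A result on complexes of vectors}\label{seccomplex}

\subsection{The result}\label{secresult}
Let $V$ be a space of dimension $n$, put $\sG:=\sG_V$, and let $a\in V$ satisfy $\la a,a\ra=1$. Fix the following data:
\begin{itemize}
\item a place $w_0\in S$ with $r_{w_0}(V)\geq1$;
\item a set $T$ of signature places, with $w_0\notin T$;
\item an integer $N$ with $6\leq N\leq n$, such that $V$ has at least $N$ positive squares at every $w\in T$;
\item an open subgroup $\mathcal K=G_V\times\prod_{v\notin S}K_v$ of $\sG(\bA)$, with every $K_v$ compact.
\end{itemize}
Put $\Omega:=\mathcal Ka=\prod_v\Omega_v$. By Lemma \ref{orbits}, it is open in the unit sphere of $V\otimes_k\bA$, and for almost all $v$ the factor $\Omega_v$ consists of all integral unit vectors. For archimedean $v$, it is a connected component of the unit sphere. For $v\in T$, it is the whole unit sphere.

\begin{dfn}
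A Hermitian matrix over $k'$ with diagonal entries $1$ is \emph{good} if
\begin{itemize}
\item all its principal minors are nonzero;
\item it is positive definite at every $w\in T$; and
\item when $w_0$ is a signature place, all its off-diagonal entries have absolute value $>1$ at $w_0$.
\end{itemize}
A tuple of vectors is good if its Gram matrix is a good matrix over $k'$.
\end{dfn}

For $g\in\sG(\bA)$, let $X_m(g)$ be the set of good tuples $\sigma\in V^{m+1}$ with $g^{-1}\sigma\in\Omega^{m+1}$. Define a topological space
\[
 Y_m:=\bigsqcup_{J\text{ good}}\{\tau\in\Omega^{m+1}:\text{the Gram matrix of $\tau$ is }J\}.
\]
The face maps of $X_\bullet(g)$ and $Y_\bullet$ are given by omitting a vector.

\begin{prp}\label{acyclic}
Suppose that $2d+5\leq N$.

\textup{(a)} For every $g\in\sG(\bA)$, the semi-simplicial set $X_\bullet(g)$ is $d$-acyclic.

\textup{(b)} For every pointed topological space $(P,o)$, the semi-simplicial set of germs at $o$ of continuous maps $P\to Y_\bullet$ is $d$-acyclic.
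\end{prp}

\subsection{Adding a vertex}
We use a common terminology for the two parts. Concatenation of tuples is written as juxtaposition, and $|\tau|$ is the length of $\tau$.

In case (a), a \emph{vertex} is an element of $X_0(g)$. A tuple of vertices is called \emph{free}, and also \emph{regular}, if it is linearly independent.

In case (b), a \emph{vertex} is a germ of a continuous map $P\to\Omega$. A tuple of vertices is good if its Gram matrix is constant and good. It is \emph{free} if there are a neighborhood $U$ of $o$ and a finite set $\Sigma$ of places such that, at every point of $U$, the tuple is linearly independent over $k'\otimes k_v$ for all places $v$ of $\bA$, and is linearly independent modulo $v$ for all $v\notin\Sigma$. It is \emph{regular} if $U$ and $\Sigma$ may be chosen so that, in addition, its Gram determinant is a unit at every $v\notin\Sigma$ throughout $U$.

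In both cases the simplices are the good tuples. Good tuples are regular, the empty tuple is good, and subtuples of good (resp.\ free) tuples are good (resp.\ free). None of these notions depends on the order of a tuple.

\begin{lem}\label{vertex}
Let $F$ and $\tau$ be tuples of vertices, with $F$ regular. Let $\mathcal C$ be a finite set of tuples of vertices which contains the empty tuple. Assume that for every $c\in\mathcal C$, the tuple $F\tau c$ is free, the tuple $Fc$ is regular if $|c|\geq2$, and
\begin{equation}\label{size}
 |F|+2|\tau|+2|c|+3\leq N.
\end{equation}
Then there is a vertex $y$ such that
\begin{enumerate}
\item[(i)] $\sigma y$ is good for every good subtuple $\sigma$ of $F\tau$;
\item[(ii)] $F\tau cy$ is free for every $c\in\mathcal C$;
\item[(iii)] $Fcy$ is regular for every nonempty $c\in\mathcal C$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof in case \textup{(a)}]
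Here (iii) follows from (ii). Condition (ii) and the non-vanishing of the minors in (i) define a nonempty Zariski open subset of the unit sphere, which is a geometrically irreducible variety.

Choose an adelic point $h$ of $\sG$ outside $w_0$ with $h_va\in g_v\Omega_v$ for all $v\notin S$, subject to two further conditions. For $w\in T$, we require $h_wa$ to be orthogonal to $F\tau$. This is possible because $|F\tau|<N$. At one place $v_1\notin S$, we require that $h_{v_1}a$ lie in the above Zariski open set, and that $\la h_{v_1}a,f\ra\notin k'$ for all $f$ in $F\tau$. This is possible by Baire's theorem.

By strong approximation, some sequence $\gamma_\nu\in\sG(k)$ converges to $h$. For large $\nu$, the vector $y=\gamma_\nu a$ is a vertex and has all the required properties, except perhaps the condition at $w_0$. Suppose that $\la\gamma_\nu a,f\ra$ is bounded at $w_0$ along a subsequence. Since $k'$ is discrete in its ring of adeles, it is then constant along a further subsequence. This contradicts the choice of $h_{v_1}$. So the condition at $w_0$ also holds for large $\nu$.
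\end{proof}

\begin{proof}[Proof in case \textup{(b)}]
We shall find a family $t=(t_f)$ of elements of $k'$, and a vertex $y$ with
\begin{equation}\label{system}
 \la y,y\ra=1,\qquad\la y,f\ra=t_f\quad\text{for all $f$ in }F\tau.
\end{equation}
The left hand sides define a submersion at every $y$ for which $F\tau y$ is linearly independent. Take a large finite set $\Sigma\supsetneq S$ of places. Outside $\Sigma$ we assume that the residue characteristic is odd, $k'/k$ is unramified, the form is unimodular, $\Omega_v$ consists of all integral unit vectors, and the hypotheses of the lemma hold modulo $v$ on a fixed neighborhood of $o$. We also assume that the residue fields outside $\Sigma$ are large in terms of $n$ and $\sharp\mathcal C$.

\smallskip
\emph{Places outside $\Sigma$.} Let $v\notin\Sigma$, with residue field $\F_q$, and let $t$ be any family which is integral at $v$. Fix a point of $P$ near $o$, and reduce modulo $v$. Put $\delta:=[k':k]$. The linear equations in \eqref{system} define an affine space $A$ over $\F_q$, with direction $(F\tau)^\perp$. Since $F$ is regular, the $\F_q$-quadratic form $\la y,y\ra$ has rank at least
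\[
 \delta(n-|F|-2|\tau|)\geq\delta(2|c|+3)\qquad(c\in\mathcal C)
\]
on this direction. So the equation $\la y,y\ra=1$ defines a geometrically irreducible quadric $Q\subset A$.

Let $c\in\mathcal C$. The same estimate and \eqref{size} give a vector $u\in(F\tau c)^\perp$ with $\la u,u\ra\neq0$. The tuple $F\tau cy$ is linearly independent whenever
\[
 \phi_c(y):=\la y,u\ra\la u,y\ra
\]
is nonzero. The quadratic part of $\phi_c$ on $A$ has rank $\delta$.

If $c$ is nonempty, let $\psi_c(y)$ be the Gram determinant of $Fcy$, with the entry $\la y,y\ra$ replaced by $1$. On $A$ it is a polynomial of degree $2$ in the inner products of $y$ with the members of $c$, and these are independent affine coordinates. Its quadratic part is a nonzero multiple of the Hermitian form given by the adjugate of $J_c$, where $J_c$ is the Gram matrix of the projection of $c$ to $F^\perp$. This adjugate is invertible, because $J_c$ is either invertible or of size one. So the quadratic part of $\psi_c$ has rank $\delta|c|$.

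Comparing ranks, we see that none of the $\phi_c$ and $\psi_c$ vanishes identically on $Q$. By the Lang--Weil estimate, $Q$ has an $\F_q$-point at which all of them are nonzero. By Hensel's lemma, it lifts to an integral solution of \eqref{system}, which depends continuously on the $v$-components of $F$, $\tau$ and $\mathcal C$ in a neighborhood of their given values. The possible $v$-components form a profinite set, so these local solutions may be glued along a finite partition into open sets. We obtain a continuous solution $y_v$ on the fixed neighborhood of $o$, and it satisfies (ii) and (iii) modulo $v$.

\smallskip
\emph{Places of $\bA$ in $\Sigma\setminus\{w_0\}$.} Choose $y^0_v\in\Omega_v$ such that all the tuples $F\tau cy_v^0$ are linearly independent at $o$. If $v\in T$, take $y^0_v$ very close to a unit vector which is orthogonal to $F\tau$ at $o$. By the implicit function theorem, there is a nonempty open set $O_v$ of families over $k'\otimes k_v$ such that, for $t\in O_v$, the system \eqref{system} has a germ of continuous solution near $y^0_v$. For $v\in T$, the members of $O_v$ are so small that the matrices in (i) are positive definite. We shrink one $O_v$ so that the minors in (i) are nonzero on it.

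\smallskip
\emph{The place $w_0$.} If $w_0$ is finite, it is not a place of $\bA$ and there is nothing to do. Otherwise, choose an isotropic vector $y^0$ at $w_0$ such that, at $o$, all $F\tau cy^0$ are linearly independent and all $\la y^0,f\ra$ are nonzero. Let $B$ be a small ball around $(\la y^0,f\ra)_f$. For all large real $\lambda$ and all $t'\in B$, the equations $\la y,y\ra=\lambda^{-2}$ and $\la y,f\ra=t'_f$ have a germ of solution near $y^0$, depending continuously on $(\lambda,t')$. Multiplying it by $\lambda$, we solve \eqref{system} for every $t\in\lambda B$. These solutions lie in one connected component of the unit sphere. After replacing $y^0$ by $-y^0$ if necessary, this component is $\Omega_{w_0}$. For large $\lambda$, the entries of every $t\in\lambda B$ have absolute value $>1$.

\smallskip
\emph{The choice of $t$.} The field $k'$ is dense in its adeles outside $w_0$, and is cocompact in its full ring of adeles. Hence there is a rational family $t$ which is integral outside $\Sigma$, lies in every $O_v$, and, if $w_0$ is archimedean, lies in $\lambda B$ for some large $\lambda$. The local solutions of \eqref{system} together form the required vertex. Note that the neighborhood of $o$ has been shrunk only finitely many times.
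\end{proof}

\subsection{A proof of Proposition \ref{acyclic}}
The following argument is modelled on the common neighbor criterion for flag complexes \cite{Me,Ka} and on the nerve theorem of \cite{MK}.

Let $F$ be a free tuple of vertices, and let $\mathcal P$ be a nonempty set of good subtuples of $F$. Let $L(F,\mathcal P)$ be the semi-simplicial set of tuples $\tau$ such that $F\tau$ is free and $\sigma\tau$ is good for all $\sigma\in\mathcal P$. Proposition \ref{acyclic} follows from the case of empty $F$ in the next lemma.

\begin{lem}
If $F$ is regular and $|F|+2d+5\leq N$, then $\widetilde\oH_d(L(F,\mathcal P);\Z)=0$.
\end{lem}
\begin{proof}
We use induction on $d$. The case $d=-1$ follows from Lemma \ref{vertex}. Let $d\geq0$ and put $L:=L(F,\mathcal P)$. We regard the empty tuple as a simplex of dimension $-1$. For $\tau\in L_m$, with $m\geq-1$, let $Z(\tau)$ be the semi-simplicial set of tuples $c=(c_0,\dots,c_j)$ of vertices such that
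\begin{itemize}
\item $c_\nu\tau\in L$ for each $\nu$;
\item $F\tau c$ is free; and
\item $Fc'$ is regular for every subtuple $c'$ of $c$ of length at least $2$.
\end{itemize}
Let $D_{m,j}$, for $m,j\geq-1$, be the free abelian group on the pairs $(\tau,c)$ with $\tau\in L_m$ and $c\in Z(\tau)_j$. These groups form a double complex.

Fix $\tau\in L_m$, and take a reduced cycle of $Z(\tau)$ of dimension $j\leq d-m-1$. Let $\mathcal C$ consist of all subtuples of the simplices occurring in it. Then $|\tau|+|c|\leq d+1$ for $c\in\mathcal C$, so \eqref{size} holds. The vertex $y$ of Lemma \ref{vertex} satisfies $yc\in Z(\tau)$ for all $c\in\mathcal C$, and so the cycle is a boundary. Consequently the total complex of $D$ is exact in degrees $\leq d-1$.

The row $j=-1$ is a subcomplex, whose homology in total degree $d-1$ is $\widetilde\oH_d(L)$. Let $D'$ be the quotient of the total complex by this row. We have just shown that the boundary map $\oH_d(D')\to\widetilde\oH_d(L)$ is surjective.

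For $j\geq0$, the row $j$ is the direct sum, over $c\in Z(\emptyset)_j$, of the augmented chain complexes of $L(Fc,\mathcal P_c)$, where
\[
 \mathcal P_c:=\{\sigma c_\nu:\sigma\in\mathcal P,\ 0\leq\nu\leq j\}.
\]
If $j\geq1$, then $Fc$ is regular and $|Fc|+2(d-j)+5\leq N$. By induction, this row is exact in total degrees $\leq d$. Thus $\oH_d(D')$ is generated by the $d$-cycles of the complexes $L(Fc_0,\mathcal P_{c_0})$ in the row $j=0$. Each of these bounds in $L$, by the cone $\tau\mapsto c_0\tau$. Hence $\widetilde\oH_d(L)=0$.
\end{proof}

\section{A proof of Theorem \ref{main}}\label{secproof}

\subsection{Spaces of type $(N,r)$}
\begin{dfn}
A space $V$ is \emph{of type $(N,r)$} if $\dim V\geq N$, and there are a place $w_0\in S$, a set $T$ of signature places with $w_0\notin T$, and signs $(\epsilon_w)_{w\in T}$, such that $\epsilon_w$ occurs at least $N$ times in the signature of $V$ at $w$, and
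\[
 r_{w_0}(V)+\sum_{w\in T}r_w(V)\geq r.
\]
A vector $a\in V$ is \emph{admissible} for these data if $\la a,a\ra$ is nonzero and has sign $\epsilon_w$ at every $w\in T$.
\end{dfn}

Admissible vectors exist by weak approximation. If $r\geq1$, we may always arrange that $r_{w_0}(V)\geq1$: otherwise remove a place of positive rank from $T$ and use it as $w_0$. Admissible vectors remain admissible after this change.

\begin{prp}\label{induction}
Let $j\geq0$, and let $W\subset V$ be spaces, with $V$ of type $(2j+6,j+1)$.

\textup{(a)} The group $\sG_V(\bA)$ acts trivially on $\CH^j(V)$.

\textup{(b)} If $W$ is of type $(2j+5,j)$, then $\CH^j(V)\to\CH^j(W)$ is injective.

\textup{(c)} If $W$ is of type $(2j+6,j+1)$, then $\CH^j(V)\to\CH^j(W)$ is bijective.
\end{prp}

This implies Theorem \ref{main}, because $0\leq i<s_V$ forces $V$, and hence $V'$, to be of type $(2i+6,i+1)$. Indeed, if $r_w(V)>i$ for some $w\in S$, take $w_0=w$ and $T=\emptyset$. Otherwise $n\geq3i+6$, and all places of $S$ are signature places by \eqref{witt}. At each of them, one sign occurs $n-r_w(V)\geq2i+6$ times, so we may take any $w_0$ and $T=S\setminus\{w_0\}$.

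Given an admissible vector $a$, we rescale the form so that $\la a,a\ra=1$. This does not change the groups, and it makes all the signs $\epsilon_w$ positive. We are then in the setting of Section \ref{secresult}.

\begin{lem}\label{complement}
In this setting, suppose that $V$ is of type $(N,r)$ with $N\geq2r+3$. Let $\sigma$ be a good tuple of $m+1$ vectors of $V$, with $N-m-1\geq5$. Then $\sigma^\perp$ is of type $(N-m-1,\,r-\max(m,1))$, with the same data.
\end{lem}
\begin{proof}
Only the inequality for the ranks needs proof. If $w_0$ is not a signature place, it follows from \eqref{witt}. Suppose that $w_0$ is a signature place. If $m\geq1$, the span of $\sigma$ contains a plane of signature $(1,1)$ at $w_0$, so it has at most $m$ squares of each sign. Thus, for every $m\geq0$, the rank at $w_0$ drops by at most $\max(m,1)$. At $w\in T$, the span is positive definite. So the rank at $w$ either is unchanged or remains at least $N-m-1\geq r-m$.
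\end{proof}

We prove Proposition \ref{induction} by induction on $j$. From now on, we assume it in all degrees less than $j$.

\subsection{A spectral sequence}
Let $e\in\{0,1\}$, and let $V$ be of type $(2j+6+e,\,j+1+e)$. Let $a$ be an admissible vector, normalized as above, and let $\mathcal K$ be any group as in Section \ref{secresult}. Proposition \ref{acyclic} applies with $d=j+e$.

Give $V^{m+1}$ the discrete topology. Let $\mathcal X_m$ be the Borel construction of $\sG_V(k)$ acting on the open subset
\[
 \{(g,\sigma):\sigma\in X_m(g)\}\subset\sG_V(\bA)\times V^{m+1}.
\]
The assignments $(g,\sigma)\mapsto g$ and $(g,\sigma)\mapsto g^{-1}\sigma$ give maps
\[
 [V]\longleftarrow\mathcal X_\bullet\xrightarrow{\ \pi\ }Y_\bullet.
\]
The first is a local homeomorphism in each degree, with fibres $X_\bullet(g)$. If $\dim V-m-1\geq5$, then $\pi:\mathcal X_m\to Y_m$ is locally trivial, by Lemma \ref{orbits}. By the same lemma, every point of $Y_m$ has the form $g^{-1}\sigma$, and $h\mapsto(hg,\sigma)$ gives a homotopy equivalence from $[\sigma^\perp]$ to the fibre over it. The resulting map $[\sigma^\perp]\to[V]$ is the natural one, followed by right translation by $g$.

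\begin{lem}\label{edge}
The pullback map
\[
 \CH^j(V)\longrightarrow\ker\Bigl(\oH^0(Y_0;\oR^j\pi_*\Lambda)\xrightarrow{\ d_0^*-d_1^*\ }\oH^0(Y_1;\oR^j\pi_*\Lambda)\Bigr)
\]
is injective. It is bijective if $e=1$.
\end{lem}
\begin{proof}
Let $C$ be the canonical truncation of $\oR\Gamma([V];\Lambda)$ to degrees $\leq j-1$, viewed as a constant complex of sheaves on $Y_\bullet$. Let $\mathcal D$ be the cone of the pullback map $C\to\oR\pi_*\Lambda$. By Lemma \ref{descent} and Proposition \ref{acyclic},
\[
 \oH^j(Y_\bullet;\oR\pi_*\Lambda)=\oH^j(\mathcal X_\bullet)=\CH^j(V),\qquad \oH^j(Y_\bullet;C)=\oH^{j+e}(Y_\bullet;C)=0.
\]
Hence $\CH^j(V)\to\oH^j(Y_\bullet;\mathcal D)$ is injective, and is bijective if $e=1$.

We claim that the $b$-th cohomology sheaf of $\mathcal D$ on $Y_m$ vanishes whenever
\begin{equation}\label{range}
 b\leq j-1\quad\text{and}\quad m+b\leq j+e.
\end{equation}
This is clear if $j=0$ or $b<-1$, so assume that $j\geq1$ and $b\geq-1$. By Lemma \ref{compact}, it suffices to show, for each $\sigma\in X_m(g)$, that restriction from $V$ to $\sigma^\perp$ is surjective in degree $b$, and is injective in degree $b+1$ if $b\leq j-2$. Since $\max(m,1)\leq j+e-b$, Lemma \ref{complement} shows that $\sigma^\perp$ is of type $(j+b+5,\,b+1)$. In particular it is of type $(2b+6,b+1)$, and if $b\leq j-2$ it is of type $(2b+7,b+1)$. The claim now follows from parts (c) and (b) of the induction hypothesis.

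Consider the spectral sequence
\[
 E_1^{m,b}=\oH^b(Y_m;\mathcal D)\Rightarrow\oH^{m+b}(Y_\bullet;\mathcal D).
\]
By the claim, $E_1^{m,b}=0$ in the range \eqref{range}, and $E_1^{m,j}=\oH^0(Y_m;\oR^j\pi_*\Lambda)$ for $m=0,1$. Therefore $\oH^j(Y_\bullet;\mathcal D)\to E_2^{0,j}$ is injective, and is bijective if $e=1$.
\end{proof}

\subsection{Removing one vector}
For a non-isotropic vector $u$, a \emph{reflection along $u$} is an isometry which is the identity on $u^\perp$. Write $s_u$ for the one which sends $u$ to $-u$.

\begin{lem}\label{inj}
Let $V$ be of type $(2j+6,j+1)$, and let $a$ be admissible. Then $\CH^j(V)\to\CH^j(a^\perp)$ is injective. The reflections along $a$, and the group $\sG_V(\bA)$, act trivially on $\CH^j(V)$.
\end{lem}
\begin{proof}
Let $x$ be in the kernel, and choose $\mathcal K$ so small that it fixes $x$. Every point of $Y_0$ has the form $g^{-1}a$ with $g\in\mathcal K$. The restriction of $x$ to the fibre over this point is the restriction of $gx=x$ to $[a^\perp]$, which is zero. So $x=0$, by Lemmas \ref{compact} and \ref{edge}.

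A reflection along $a$ centralizes $\sG_{a^\perp}$, and therefore acts trivially on $\CH^j(V)$. So does the element $s_a\gamma s_a^{-1}\gamma^{-1}$ of $\sG_V(k)$, for every $\gamma\in\sG_V(k)$. For a suitable $\gamma$ this element is not central. The kernel of the action of $\sG_V(\A_S)$ is closed and normal, and thus is the whole group.
\end{proof}

\begin{lem}\label{surj}
Let $V$ be of type $(2j+7,j+2)$, and let $a$ be admissible. Then $\CH^j(V)\to\CH^j(a^\perp)$ is bijective.
\end{lem}
\begin{proof}
Put $W:=a^\perp$. It is of type $(2j+6,j+1)$, so Lemma \ref{inj} applies to it. Let $x\in\CH^j(W)$. For $y\in Y_0$, choose $g\in\sG_V(\bA)$ with $gy=a$. This identifies the cohomology of $\pi^{-1}(y)$ with that of $[W]$. In degree $j$ the identification does not depend on $g$, since $\sG_W(\bA)$ acts trivially. As $g$ may locally be chosen to depend continuously on $y$, the class $x$ defines a section $\tilde x\in\oH^0(Y_0;\oR^j\pi_*\Lambda)$. By Lemma \ref{edge}, it remains to show that $d_0^*\tilde x=d_1^*\tilde x$.

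By Lemma \ref{orbits}, a point of $Y_1$ has the form $g^{-1}(a,a')$, where $(a,a')$ is a good pair and $a'\in\sG_V(k)a$. Put $W':=\{a,a'\}^\perp$, and take any $\gamma\in\sG_V(k)$ with $\gamma a'=a$. The stalks of the two sections at this point are the pullbacks of $x$ under the inclusion $W'\subset W$ and under $\gamma:W'\to W$. It suffices to extend the latter map to an isometry of $W$ which acts trivially on $\CH^j(W)$.

If $k'\neq k$, then $\mathrm U(W)$ is generated by $\mathrm{SU}(W)$ and the reflections along one admissible vector. So every isometry of $W$ acts trivially, and Witt's theorem gives the extension.

Suppose that $k'=k$, and put
\[
 \kappa:=\la a-a',a-a'\ra=2-2\la a,a'\ra.
\]
Since the pair is good, $\kappa$ is nonzero and is positive at every $w\in T$. We check that $W$ represents $\kappa$ at each real place. This is clear where $W$ is indefinite. Where $W$ is positive definite, so is $V$, and $\kappa>0$. Where $W$ is negative definite, $a$ and $a'$ lie on the same sheet of a two-sheeted hyperboloid, and $\kappa<0$. By the Hasse--Minkowski theorem, there is $u\in W$ with $\la u,u\ra=\kappa$, and $u$ is admissible. The isometry $s_us_{a-a'}$ has trivial spinor norm and sends $a'$ to $a$, so we may take $\gamma$ to be a lift of it. On $W'$ it agrees with $s_u$, which acts trivially on $\CH^j(W)$ by Lemma \ref{inj}.
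\end{proof}

\subsection{A proof of Proposition \ref{induction}}
Part (a) is contained in Lemma \ref{inj}. Call a space \emph{large} if it has dimension at least $2j+7$ and rank at least $j+2$ at some place of $S$. For a large space we may take $T=\emptyset$, and then every non-isotropic vector is admissible. By Lemma \ref{surj}, every inclusion of large spaces induces a bijection on $\CH^j$.

Let $W$ be of type $(2j+5+e,\,j+e)$, where $e\in\{0,1\}$. Form an orthogonal sum $W\oplus k'a$, where $\la a,a\ra$ has sign $\epsilon_w$ at every $w\in T$. If $w_0$ is a signature place, let $\la a,a\ra$ have there a sign of least multiplicity in $W$. Then $W\oplus k'a$ is of type $(2j+6+e,\,j+1+e)$, and $a$ is admissible. Indeed, at a signature place $w_0$, the rank increases by one unless it already equals $\frac12\dim W\geq j+2$. At any other place $w_0$, use \eqref{witt}. Repeating the construction, we reach a large space $W^+\supset W$. By Lemmas \ref{inj} and \ref{surj}, the map $\CH^j(W^+)\to\CH^j(W)$ is injective, and it is bijective if $e=1$.

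Now let $W\subset V$ be as in (b) or (c). Write $W^+=W\oplus W_1$, and put $U:=V^+\oplus W_1$. This large space contains both $W^+$ and $V^+$. In the commutative diagram
\[
 \begin{array}{ccc}
 \CH^j(U)&\longrightarrow&\CH^j(W^+)\\
 \downarrow&&\downarrow\\
 \CH^j(V)&\longrightarrow&\CH^j(W),
 \end{array}
\]
the upper and left maps are bijective. The right map is injective in case (b) and bijective in case (c). The same therefore holds for the lower map. This finishes the induction, and with it the proof of Theorem \ref{main}.

\end{document}
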